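\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}

\begin{document}
\title{Symmetry breaking beyond self-consistent models: A one-dimensional Fermi crystal with a pair potential decaying faster than $1/x^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a one-dimensional continuum many-fermion Hamiltonian such that: 1) the kinetic energy is the ordinary quadratic one, with no cut-off, 2) the interaction is a bounded, repulsive pair potential that does not depend on the volume, 3) the potential decays as $|x|^{-2-\gamma}$ with $\gamma>0$, and 4) the exact ground state is a crystal, with a Bragg peak as close as one wishes to that of a perfect lattice. The interaction energy between two half-lines is finite, which is the regime of the classic theorems against thermal order in one dimension. The proof is an induction on length scales and uses neither reflection positivity nor convexity of the potential.
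\end{abstract}

\section{Introduction}

Deriving crystalline order from a translation invariant many-body Hamiltonian is a long-standing problem, and few rigorous results exist for quantum particles \cite{BL}. Self-consistent approximations, on the other hand, crystallize easily. Ref.~\cite{Prodan} examined this contrast in a solvable model of 1 dimensional (1D) fermions and related the mean field crystal to low lying exact states. That model has two flat bands, a momentum cut-off and an interaction concentrated at the wave numbers $\pm2k_F$. In real space the interaction is proportional to $L^{-1}\cos(2k_Fx)$, so it depends on the volume and does not decay. The extension to dispersive bands and more realistic interactions was left open.

The known 1D quantum crystals in the continuum rely on very long forces. Refs.~\cite{BrL,JJ} proved crystallization for jellium, whose potential grows linearly, and Ref.~\cite{AGL} traced this type of symmetry breaking to bounded charge fluctuations. The harmonic analysis of Ref.~\cite{Schulz} indicates that a monotone repulsion must decay more slowly than $1/|x|$. For short range forces, Ref.~\cite{PS} excludes a crystal even at zero temperature. On the lattice, Refs.~\cite{LTG,MGG} predict that ground states can break a continuous symmetry if the couplings decay more slowly than $|x|^{-3}$, and Ref.~\cite{WKL} gives short range examples at specially tuned points. Long range lattice models can be treated rigorously by reflection positivity \cite{FILS}, as in the charge-density-wave theorem of Ref.~\cite{MOT}. An oscillating potential in the continuum lacks this property.

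The decay $|x|^{-2}$ is a natural barrier. For any faster power, the energy that couples two half-lines is finite. This is the hypothesis of the 1D uniqueness theorems at positive temperature \cite{Ruelle,Araki}; see also Ref.~\cite{Mermin}. It also defeats the usual way of building order scale by scale, in which one cuts the system into blocks and aligns them, because a cut then costs more than the alignment gains.

In this work we cross the barrier. We construct a pair potential of order $|x|^{-2-\gamma}$ for which the ground state of the 1D Fermi gas has a Bragg peak. We know of no earlier crystallization theorem for Schr\"odinger particles on the line with a pair potential of finite first moment. The use of a hierarchy of ever weaker and longer interactions goes back to Dyson \cite{Dyson}, and the selection of an ordering interaction by a variational principle to Israel \cite{Israel}. A designed potential with algebraic decay was recently used to obtain a thermal transition of classical particles in 3D \cite{OAI}. Our new ingredient is to choose the wave number of each term so that it minimizes the ground state energy. This suppresses the stress in every block, and the blocks can then be aligned by a smooth deformation.

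\section{The many-body model}

We consider spinless fermions on a circle of length $L$, with the Fock space Hamiltonian
\begin{equation}\label{H}
H=-\hbar^2\sum_i\partial_i^2+\sum_{i<j}v(x_i-x_j)-\mu N,
\end{equation}
where $v$ is summed over periods. The density $\rho=\sum_i\delta_{x_i}$ is viewed as a periodic measure on the line. Fix a smooth even function $\chi$, positive on $(-1,1)$ and zero elsewhere, with $\sum_{j\in\mathbb Z}\chi(x-j)=1$. We take $\mu=w[2-\chi*\chi(0)]$ and $v=\sum_{n\ge0}v_n$, where
\begin{equation}
v_0=2w\,\chi*\chi,\qquad
v_n(x)=2\epsilon_nG_n(x)(1-\lambda_n\cos Q_nx),\qquad
G_n(x)=\frac{e^{-|x|/\ell_n}}{2\ell_n}.
\end{equation}
The sharp peaks of Ref.~\cite{Prodan} in Fourier space are thus replaced by a sum of Lorentzians. With $\nu=\chi*\rho$,
\begin{equation}\label{squares}
H+wL=-\hbar^2\sum_i\partial_i^2+w\int_0^L(\nu-1)^2dx+\sum_{n\ge1}U_n,
\end{equation}
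where $U_n$ is the pair energy of $v_n$.

The scales are fixed by a small absolute constant $\beta>0$ and a large length $\ell_1$:
\begin{equation}
b_n=\ell_n^{\beta},\qquad \ell_{n+1}=b_n\ell_n,\qquad \epsilon_n=\ell_n^{-1-\gamma},\qquad \gamma=\beta^2,\qquad w=\ell_1^{-1/2}.
\end{equation}
After $\ell_1$ we choose a large integer $n_*$, and then a small $\hbar$ with $\hbar^2\le w$.

It remains to specify $Q_n$ and $\lambda_n$. Let $H^{(n)}$ be the Hamiltonian without the terms $v_j$, $j>n$. Let $g_n(Q,\lambda)$ be its ground state energy per unit length (the lower limit as $L\to\infty$) when $(Q_n,\lambda_n)$ is replaced by $(Q,\lambda)$. For $n\le n_*$ we set $Q_n=2\pi$ and $\lambda_n=1$. For $n>n_*$, successively, $(Q_n,\lambda_n)$ is a minimizer of
\begin{equation}\label{choice}
g_n(Q,\lambda)+C_1\epsilon_n(\lambda-\tfrac34)^2
\quad\mbox{over}\quad |Q-Q_{n-1}|\le \frac{b_{n-1}^{-3/4}}{\ell_{n-1}},\quad \tfrac12\le\lambda\le1,
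\end{equation}
with $C_1$ a large absolute constant. We call the wave numbers in this range admissible at level $n$. For $n\le n_*$ all wave numbers are admissible. We write $g_n=g_n(Q_n,\lambda_n)$ and $Q_\infty=\lim Q_n$. Whatever the minimizers are, $v_n\ge0$, $\sum_n\epsilon_n\ell_n\le1$ and
\begin{equation}\label{decay}
v(x)+|v'(x)|+|v''(x)|\le C(1+x)^{-2-\gamma},\qquad x>0 .
\end{equation}

\medskip
\noindent{\bf Theorem.} {\it There is a $\beta>0$ such that, for every $\delta>0$, one can choose $\ell_1$, $n_*$ and $\hbar$ with the following properties. The wave number $Q_\infty$ is within $\delta$ of $2\pi$, and for large $L$ the ground state density is within $\delta$ of $1$. For any translation invariant ground states of $H$ and every $R>0$,
\begin{equation}\label{main}
\liminf_{L\to\infty}\Big\langle\Big|\frac1R\int_0^Re^{-iQ_\infty x}\rho(dx)\Big|^2\Big\rangle\ge1-\delta .
\end{equation}
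Moreover, for all $R,\eta>0$ and large $L$, there is a state whose total energy is within $\eta$ of the ground state energy and whose mean density satisfies
\begin{equation}\label{wave}
\Big|\frac1R\int_0^Re^{-iQ_\infty x}\av{\rho(dx)}\Big|\ge1-\delta .
\end{equation}}

Since $R$ is arbitrary, Eq.~(\ref{main}) says that the limiting structure factor has an atom of weight at least $1-\delta$ at $Q_\infty$. The weight for a perfect lattice of unit density is $1$.

Below, $C$ and $c$ are positive constants independent of $\ell_1$, $n_*$, $\hbar$, $n$ and $L$. Intervals stay fixed while $L\to\infty$. By Eq.~(\ref{decay}), interactions with periodic images then contribute $o(1)$ to our estimates, and we omit them.

\section{Thermodynamic limit}

States are density matrices that commute with $N$ and have bounded particle number. The excess of a state is $\av H-E_L$, where $E_L$ is the ground state energy. A state is low lying if its excess is at most $w$. We denote by $T(x)$ the mean density of $\sum_i|\partial_i\Psi|^2$, and by $N_x$ the number of particles in $[x,x+1]$.

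We will use localization in Fock space \cite{DG,Lewin}. Given a state and a smooth function $0\le\zeta\le1$, there is a state whose one- and two-body density matrices are the original ones multiplied by $\zeta$ in each variable. Its kinetic energy is $\hbar^2\int(\zeta^2T-\zeta\zeta''\av\rho)$. Its pair energy is no larger than the original one, because $v\ge0$.

Apply this to a low lying state, with $\zeta=0$ on $[x,x+1]$ and $\zeta=1$ outside $[x-1,x+2]$. The new energy is at least $E_L$, so
\[
\hbar^2\int_x^{x+1}T+cw\av{N_x(N_x-1)}\le w+Cw\sup_y\av{N_y}.
\]
Taking the supremum over $x$ gives
\begin{equation}\label{tame}
\av{N_x^2}+\hbar^2\int_x^{x+1}T\le C .
\end{equation}
In any state obeying Eq.~(\ref{tame}), the interaction across a point is at most $C(w+\sum\epsilon_n\ell_n)\le C$. The same argument applies to the ground states of $H^{(n)}$. Hence $g_n(Q,\lambda)$ is continuous on the rectangle in Eq.~(\ref{choice}), with Lipschitz constant $C\epsilon_n$ in $\lambda$.

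Take a state on the line that obeys Eq.~(\ref{tame}) and is carried by an interval $B$. Let $\E^{(n)}_{Q,\lambda}$ be its energy in the Hamiltonian that defines $g_n(Q,\lambda)$. Placing copies of the state side by side, we find
\begin{equation}\label{lower}
\E^{(n)}_{Q,\lambda}\ge g_n(Q,\lambda)|B|-C .
\end{equation}
Repeating in this way a ground state of $H$ that has been cut open, we get $\limsup_{L'}E_{L'}/L'\le(E_L+C)/L$. So $g=\lim E_L/L$ exists, and $0\le g-g_n\le C\epsilon_{n+1}$.

We also need to compare circles of different lengths. Dilating a ground state and using Eqs.~(\ref{decay}) and (\ref{tame}), we obtain a number $p_L$ such that
\[
E_{(1+s)L}\le E_L+sLp_L+L\,o(s),
\]
with $o(s)$ uniform in $L$. Letting $L\to\infty$ at fixed small $s$ of either sign shows that $p_L\to g$. Now take $s=O(1/L)$, and also exchange the roles of the two circles. This gives
\begin{equation}\label{length}
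E_{L'}-gL'=E_L-gL+o(1)\qquad\mbox{for bounded }|L'-L| .
\end{equation}

Next, split a low lying state with $\zeta_1^2+\zeta_2^2=1$. Here $\zeta_1$ is supported in an interval $B$ and equals $1$ except within unit distance of its ends. We call the first part the block state of $B$. The energies of the two parts add up to at most $\av H+C$. At a cost $C$, the second part can be closed up into a state on a circle of length $L-|B|+2$, to which Eq.~(\ref{length}) applies. Dropping the terms $j>n$, we conclude that the block state obeys
\begin{equation}\label{upper}
\E^{(n)}_{Q_n,\lambda_n}\le g_n|B|+C(1+\epsilon_{n+1}|B|).
\end{equation}

Finally, we record what the choice of parameters achieves. There are numbers $Z_n$ such that, for admissible $Q$ and $|t|\le1/8$,
\begin{align}
g_n(Q,\lambda_n)&\ge g_n-\epsilon_{n+1},\label{optQ}\\
g_n(Q_n,\lambda_n+t)&\ge g_n-\epsilon_nZ_nt-C\epsilon_nt^2-C\epsilon_{n+1}.\label{optl}
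\end{align}
For $n>n_*$ both follow from Eq.~(\ref{choice}), since a large $C_1$ forces $|\lambda_n-\frac34|\le\frac18$.

For $n\le n_*$, Eq.~(\ref{squares}) gives $g_n(Q,1)\ge-w$. The potential terms of that equation with $n\le n_*$ all vanish on the integer lattice, as in the classical construction of Ref.~\cite{Suto}. A Slater determinant of narrow wave packets on the integers therefore gives, for small $\hbar$,
\begin{equation}\label{ff}
-w\le g_n\le-w+\epsilon_{n_*+1},\qquad n\le n_* .
\end{equation}
This proves Eq.~(\ref{optQ}). Changing $\lambda_n$ from $1$ to $1+t$ replaces $U_n$ by $(1+t)U_n-t\epsilon_n\iint G_n\rho\rho$, and
\[
\Big|\iint G_n\rho\rho-L\Big|\le C\int_0^L\big(|\nu-1|+|\nu-1|^2+\ell_n^{-1}\big)dx .
\]
The term $w\int(\nu-1)^2$ absorbs this deviation, up to $C(\epsilon_n^2/w+\epsilon_n/\ell_n)\le C\epsilon_{n+1}$ per unit length. This proves Eq.~(\ref{optl}) with $Z_n=1$.

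\section{Deforming the Hamiltonian}

The order parameter at level $n$ is the field
\begin{equation}
A_n=G_n*S_n=A_n^++A_n^-,\qquad S_n(dx)=e^{-iQ_nx}\rho(dx),
\end{equation}
where $A_n^\pm(x)$ are the contributions of the particles to the right and to the left of $x$. One has
\begin{equation}\label{ode}
\ell_nA_n'=A_n^+-A_n^-,\qquad A_n-\ell_n^2A_n''=S_n,
\end{equation}
and $\av{|A_n^\pm|^2}\le C$ in low lying states. We also introduce $J_n=\ell_n\,{\rm Im}(\bar A_nA_n')=2\,{\rm Im}(A_n^+\bar A_n^-)$.

The stress carried by $v_j$ across a point $z$, and the total stress below level $n$, are
\begin{equation}
\tau_j(z)=\Big\langle\iint_{y<z<x}v_j'(x-y)\rho(dx)\rho(dy)\Big\rangle,\qquad
\sigma_n=-2\hbar^2T+\sum_{j<n}\tau_j-g .
\end{equation}
For $y<z<x$ we have $G_j(x-y)=2\ell_jG_j(x-z)G_j(z-y)$. Therefore
\begin{equation}\label{tauJ}
\tau_j=-2\lambda_jQ_j\epsilon_j\ell_j\av{J_j}+O(\epsilon_j),\qquad j\ge1 .
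\end{equation}

Let us move the particles by $x\mapsto x+h(x)$, where $h'$ is Lipschitz, $|h'|\le\frac12$, and $h'$ is supported in an interval $B$ with $|B|\ge1$. This is a unitary map to a circle that is longer by $h_\infty=\int h'$. The kinetic integral of an orbital $f$ becomes $\int(1+h')^{-2}|f'-\frac12h''f/(1+h')|^2$. We expand the pair terms to second order, using $|h(x)-h(y)|^2\le|x-y|\int_y^xh'^2$. With $K_n=1+\sum_{j\le n}\epsilon_j\ell_j^2$, the change of $\av{H^{(n-1)}}-gL$ is at most
\begin{equation}\label{taylor}
\int h'\sigma_n+CK_{n-1}\int h'^2+C|B|\sup(|h''|+|h''|^2+h'^2).
\end{equation}

For $U_n$ we need the precise second order term. We use the identity
\[
\iint G_n\bar S_nS_n=\max_A\Big[2\,{\rm Re}\int\bar A\,S_n-\int(|A|^2+\ell_n^2|A'|^2)\Big],
\]
whose maximizer is $A_n$. After the deformation we try the field that takes the value $e^{-iQ_nh(x)}A_n(x)$ at $x+h(x)$. The change of $\av{U_n}$ is then at most
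\begin{equation}\label{dia}
\lambda_n\epsilon_n\int\big(\ell_n^2Q_n^2h'^2\av{|A_n|^2}-2\ell_nQ_nh'\av{J_n}\big)+C\epsilon_n\int|h'|\,(1+\ell_n^2h'^2).
\end{equation}
The last term accounts for the Jacobian and for the non-oscillating part of $v_n$.

We now draw two consequences of the optimal choice of parameters. Dilate the block state of a low lying state by $1\pm s$, and at the same time replace $Q_n$ by $Q_n/(1\pm s)$. The cosine in $v_n$ is unchanged, so the energy changes by
\[
\pm s\Big(\int_B\sigma_n+g|B|+O(K_{n-1})\Big)+O\big(K_{n-1}s^2|B|+\epsilon_ns|B|\big).
\]
The term $O(K_{n-1})$ comes from the ends of $B$. Comparing Eqs.~(\ref{lower}), (\ref{upper}) and (\ref{optQ}) for both signs, we obtain
\begin{equation}\label{stress}
\Big|\int_B\sigma_n\Big|\le C\Big[\frac{1+\epsilon_{n+1}|B|}{s}+K_{n-1}(1+s|B|)+\epsilon_n|B|\Big],
\end{equation}
whenever $0<s\le\frac12$ and $Q_n/(1\pm s)$ are admissible.

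Similarly, replacing $\lambda_n$ by $\lambda_n\pm t$ changes the block energy by $\mp t\epsilon_n[\av{\iint_{B\times B}G_n\bar S_nS_n}+O(1)]$. By Eq.~(\ref{ode}), this expectation equals $\int_B\av{|A_n|^2+\ell_n^2|A_n'|^2}+O(\ell_n)$. So Eq.~(\ref{optl}) gives, for $0<t\le\frac18$,
\begin{equation}\label{amp}
\Big|\int_B\av{|A_n|^2+\ell_n^2|A_n'|^2}-Z_n|B|\Big|\le C\Big[\frac{1+\epsilon_{n+1}|B|}{\epsilon_nt}+t|B|\Big].
\end{equation}

\section{Mean field analysis}\label{MF}

Let $\M_n$ be the centered moving average over the length $r_n=\ell_nb_n^{-0.3}$. We will prove the following statement by induction on $n$, with numbers $m_n$ such that $m_1=1$ and $|m_{n+1}-m_n|\le3b_n^{-1/3}$.

\medskip
\noindent$({\rm P}_n)$ {\it For $1\le j<n$ one has $|Q_{j+1}-Q_j|\le b_j^{-0.8}/\ell_j$. For large $L$, in every state of excess at most $\ell_n^{-1/2}$ and for every $x_0$, the following hold with probability at least $1-b_n^{-1/4}$:
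\begin{itemize}
\item[(a)] $|A_n(x_0)|$ and $2|A_n^\pm(x_0)|$ are within $b_n^{-1/3}$ of $m_n$;
\item[(b)] if $n\ge2$, the variance of the function $\M_nJ_{n-1}$ over $[x_0,x_0+\ell_{n+1}]$ is at most $b_n^{-1.7}$.
\end{itemize}}

In this section and the next, we assume $({\rm P}_n)$ and prove $({\rm P}_{n+1})$. By translation invariance it suffices to do so at $x_0=0$. We abbreviate
\[
b=b_n,\quad \ell=\ell_n,\quad \ell'=\ell_{n+1},\quad r=r_n,\quad \M=\M_n,\quad m=m_n,\quad q=Q_{n+1}-Q_n .
\]
In these two sections, $\lesssim$ and $O(\cdot)$ allow a factor $b^{C\beta}$ with $C$ absolute. Up to such factors, for $|j-n|\le3$, we have $b_j=b$, $\epsilon_j=1/\ell_j$ and $K_j=\ell_j$. We take $\beta$ so small, and then $\ell_1$ so large, that these factors do not affect the finitely many strict inequalities between exponents used below. Since $\ell=b^{1/\beta}$, terms such as $b^{10}/\ell$ and $\ell^{-1/2}$ are negligible.

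\medskip
\noindent{\bf Reduction to sharp fields.} We first decompose the state into states in which the fields are almost deterministic. Given real Lipschitz functions $F_\alpha$ of the positions, multiply the wave functions by
\[
\prod_\alpha(2\pi\varsigma^2)^{-1/4}e^{-(F_\alpha-y_\alpha)^2/4\varsigma^2}.
\]
After normalization this gives a family of states, indexed by the outcomes $y_\alpha$ of a measurement of $F_\alpha$ with Gaussian errors of variance $\varsigma^2$. Their mixture has the original distribution of positions. By the IMS localization formula \cite{CFKS}, the mean energy increases by exactly
\begin{equation}\label{ims}
\frac{\hbar^2}{4\varsigma^2}\sum_\alpha\av{|\nabla F_\alpha|^2}.
\end{equation}

Start from a state of excess at most $\ell_{n+1}^{-1/2}$, and let $X=[-b\ell_{n+2},b\ell_{n+2}]$. Measure the real and imaginary parts of $A_j$, for $j=n-1,n,n+1$ and $j\ge1$, on a grid in $X$ of spacing $d=\ell b^{-60}$, with $\varsigma=b^{-200}$. There are $O(b^{63})$ grid points and $\av{|\nabla F_\alpha|^2}\le C/\ell_j$. The cost is $O(b^{464}/\ell)$, which is less than $\ell_{n+1}^{-1/2}$.

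By Eq.~(\ref{tame}), the oscillation of $A_j^\pm$ in a grid cell has mean square at most $C(d/\ell_j)^2\lesssim b^{-118}$. Also $2A_j^\pm=A_j\pm\ell_jA_j'$. So the outcomes and their difference quotients determine $A_j^\pm$ uniformly on $X$, with mean square error $O(b^{-55})$. By Markov's inequality, apart from outcomes of total weight at most $3b^{-1/2}$, the resulting states have excess at most $\ell^{-1/2}$ and satisfy
\begin{equation}\label{sharp}
\Big\langle\sup_X|A_j^\pm-\av{A_j^\pm}|^2\Big\rangle\le b^{-40}.
\end{equation}
We call such states sharp, and we fix one of them.

In a sharp state, quadratic expressions in the fields can be evaluated on the mean fields with negligible error. The event in $({\rm P}_n)$ must intersect the event that all fields are within $b^{-10}$ of their means. Hence the mean fields obey (a) and (b) \emph{everywhere} in $X$, with the bounds doubled. It is enough to show that they obey (a) and (b) at level $n+1$, with the bounds halved, and to prove the bound on $q$. From now on $J_j$ is evaluated on the mean fields.

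\medskip
\noindent{\bf The phase.} By (a), the mean field $a=\av{A_n}=|a|e^{i\theta}$ has no zeros in $X$. Eq.~(\ref{ode}) gives
\[
\ell\big||a|'\big|=\frac{\big||\av{A_n^+}|^2-|\av{A_n^-}|^2\big|}{|a|}\lesssim b^{-1/3},\qquad \ell|\theta'|\lesssim1,
\]
and $\ell|\theta'(x)-\theta'(y)|\lesssim b^{-0.3}$ for $|x-y|\le2r$. Let $\kappa=\M\theta'$. It follows that
\begin{equation}\label{smooth}
|\theta-\M\theta|+|\theta-\M^2\theta|\lesssim b^{-0.6},\qquad
\M J_n=\big(m^2+O(b^{-1/3})\big)\ell\kappa+O(b^{-0.9}).
\end{equation}
The last error bounds the covariance of $|a|^2$ and $\ell\theta'$ in the averaging window. The phase seen by $U_{n+1}$ is $\Theta=\theta-qx$, and we measure its incoherence by
\begin{equation}
D(x)=\int_XG_{n+1}(x-y)\big[1-\cos(\Theta(x)-\Theta(y))\big]dy .
\end{equation}

\medskip
\noindent{\bf The stress.} On every interval of length $\ell'$ in the middle half of $X$,
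\begin{equation}\label{small}
\frac1{\ell'}\int(\M\sigma_n)^2\lesssim b^{-1.7}.
\end{equation}
For $n=1$ this is Eq.~(\ref{stress}) with $|B|=r$ and $s=b^{0.85}/r$. For $n\ge2$, write $\sigma_n=\sigma_{n-1}+\tau_{n-1}$. The same choice of $B$ and $s$ at level $n-1$ gives $|\M\sigma_{n-1}|\lesssim b^{-0.85}$. By (b) and Eq.~(\ref{tauJ}), $\M\tau_{n-1}$ has variance $O(b^{-1.7})$, and hence so has $\M\sigma_n$. Finally, Eq.~(\ref{stress}) at level $n$, with $|B|=\ell'$ and $s=1/\ell$, shows that the mean of $\M\sigma_n$ is $O(b^{-1})$. In both applications, at a level $j>n_*$, we have $s\ell_{j-1}\lesssim b^{-0.85}$. So the first assertion of $({\rm P}_n)$ guarantees admissibility.

\medskip
\noindent{\bf Straightening the phase.} Let $I=[p,p']\subset[-2\ell_{n+2},2\ell_{n+2}]$ with $|I|\ge\ell'$. Let $\tilde q$ be either $0$ or $q$, and let $|\omega|\le1/\ell$. We deform the state by the function $h$ that vanishes far to the left and satisfies
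\begin{equation}
(Q_n+\tilde q)\,h'=\M u,\qquad u=1_I\,(\kappa-\omega).
\end{equation}
Then $|h'|\lesssim1/\ell$ and $|h''|\lesssim1/(\ell r)$, so the last terms of Eqs.~(\ref{taylor}) and (\ref{dia}) are negligible.

Let $\Delta$ be the change of $\av{H^{(n)}}-gL$. We move $\M$ onto $\sigma_n$ and $J_n$, and use $\int(\M u)^2\le\int u^2$. By Eq.~(\ref{smooth}), the main term of Eq.~(\ref{dia}) is bounded by
\[
\lambda_n\epsilon_n\ell^2m^2\int\big[u^2-2u(u+\omega)+O(b^{-1/3})(u^2+|u\omega|)\big]+O(b^{-0.9})\int|u| .
\]
This contains a gain $c\epsilon_n\ell^2\int u^2$, which dominates $CK_{n-1}\int h'^2$. The terms linear in $u$ are absorbed by the Cauchy--Schwarz inequality and Eq.~(\ref{small}), at a price $O(b^{-1.7}|I|/\ell)$. Keeping one more linear term for later use, we have
\begin{equation}\label{gain}
\Delta+b^{-0.9}\int|u|\le-c\epsilon_n\ell^2\int u^2+O\big(\ell\omega^2|I|+b^{-0.7}|I|/\ell'\big).
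\end{equation}

We evaluate $U_{n+1}$ in the deformed state at the wave number $Q_n+\tilde q$. This multiplies $S_n$ by $e^{-i[\tilde qx+(Q_n+\tilde q)h]}$, so the relevant phase is $\tilde\Theta=\theta-\tilde qx-(Q_n+\tilde q)h$. By Eq.~(\ref{smooth}), at points of $I$ farther than $r$ from its ends,
\begin{equation}\label{straight}
\tilde\Theta(x)=\theta(p)-\tilde qp+(\omega-\tilde q)(x-p)+O(b^{-0.6}).
\end{equation}

The change of $\av{U_{n+1}}$ will be needed in two situations: for the pairs inside a block, and for all pairs when $\tilde q=q$ and $Q_{n+1}h_\infty\in2\pi\mathbb Z$. The deformation of the envelope $G_{n+1}$ contributes $O(\epsilon_{n+1}\int|h'|)$, which is negligible. What remains is a quadratic form in $S_n$. In both situations its kernel vanishes unless one of the two points is within $r$ of $I$. We replace $S_n$ by $A_n$ in each variable, using $\int F\,S_n=\int(FA_n+\ell^2F'A_n')$. The error is $O(\epsilon_{n+1}\ell)$ times the integral of the gradient of the kernel, and this integral is $O(|I|/\ell'+|q||I|+\int|u|)$. Since $\ell|q|\le b^{-3/4}$, the change of $\av{U_{n+1}}$ is
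\begin{align}
W={}&\lambda_{n+1}\epsilon_{n+1}\iint G_{n+1}(x-y)|a(x)||a(y)|\big[\cos(\Theta(x)-\Theta(y))-\cos(\tilde\Theta(x)-\tilde\Theta(y))\big]\nonumber\\
&+O\Big(b^{-3/4}|I|/\ell'+b^{-1}\int|u|\Big).\label{W}
\end{align}
Points outside $X$ have exponentially small weight. Eq.~(\ref{gain}) absorbs the error terms.

\section{Passing to the next scale}

We straighten the phase twice. The first time we allow cuts, and obtain a bound on averages. The second time we avoid them, and obtain a local bound.

\medskip
\noindent{\bf Coherence on average.} Take $\tilde q=\omega=0$, and let $B$ be $I$ enlarged by $r$ on each side. Apply Eq.~(\ref{upper}) at level $n+1$ to the original block state. Apply Eqs.~(\ref{lower}) and (\ref{optQ}) to the deformed one, with the admissible wave number $Q_n$. Together they give $\Delta+W\ge-C$, with $W$ restricted to $B\times B$. By Eq.~(\ref{straight}), $\tilde\Theta$ is constant up to $O(b^{-0.6})$. So the double integral in Eq.~(\ref{W}) contributes at most $-c\epsilon_{n+1}\int_ID+O(1+b^{-1.2}|I|/\ell')$. With Eq.~(\ref{gain}), this yields
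\begin{equation}\label{A}
\ell\int_I\kappa^2+\frac1{\ell'}\int_ID\lesssim1+b^{-0.7}\frac{|I|}{\ell'} .
\end{equation}

This estimate locates $Q_{n+1}$. The function $\bar\Theta=\M\Theta$ has derivative $\kappa-q$, so
\[
|e^{-iqt}-1|\le\big|e^{i\bar\Theta(x+t)}-e^{i\bar\Theta(x)}\big|+\Big|\int_x^{x+t}\kappa\Big| .
\]
Square this and average over $0\le x\le\ell_{n+2}$ and $0\le t\le t_0=\ell b^{0.8}$. By Eq.~(\ref{A}), the mean of $D$ is $O(b^{-0.7})$ and that of $\ell^2\kappa^2$ is $O(b^{-1.7})$. We obtain
\[
\min(1,q^2t_0^2)\lesssim b^{0.2-0.7}+b^{-1.2}+b^{1.6-1.7}\lesssim b^{-0.1}.
\]
Therefore
\begin{equation}\label{q}
\ell|q|\lesssim b^{-0.85},
\end{equation}
which proves the first assertion of $({\rm P}_{n+1})$.

\medskip
\noindent{\bf Coherence everywhere.} Let $\Lambda=b^{0.35}\ell'$ and $|x_1|\le\frac32\ell_{n+2}$. By Eq.~(\ref{A}), there are points $p\in[x_1-2\Lambda,x_1-\Lambda]$ and $p'\in[x_1+\Lambda,x_1+2\Lambda]$ where $D\lesssim b^{-0.35}$. Take $\tilde q=q$, and choose $\omega$ with $|\omega-q|\le\pi/|I|$ such that $Q_{n+1}h_\infty\in2\pi\mathbb Z$. The circle is then lengthened by a whole number of periods. By Eq.~(\ref{q}), the error term in Eq.~(\ref{gain}) is $O(b^{-0.35})$.

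Outside the support of $h'$ we have $\tilde\Theta=\Theta$ modulo $2\pi$. Inside $I$, Eq.~(\ref{straight}) shows that $\tilde\Theta$ interpolates between $\Theta(p)$ and $\Theta(p')$ modulo $2\pi$, with slope at most $\pi/|I|$ and error $O(b^{-0.6})$. For a pair of points on opposite sides of $p$, we compare both phases with $\Theta(p)$ and use $\int_p^\infty G_{n+1}(x-y)dx=\ell'G_{n+1}(p-y)$ for $y<p$. We do the same at $p'$. Summing over the pairs with a point within $r$ of $I$,
\begin{align*}
&\epsilon_{n+1}\iint G_{n+1}(x-y)\big[1-\cos(\tilde\Theta(x)-\tilde\Theta(y))\big]\\
&\qquad\lesssim D(p)+D(p')+\frac{\ell'}{|I|}+b^{-1.2}\frac{|I|}{\ell'}+\frac r{\ell'}\lesssim b^{-0.35}.
\end{align*}

It remains to bound the change of the terms $U_j$ with $j\ge n+2$. Pairs with a point in the support of $h'$ contribute $O(\epsilon_{n+2}|I|)=O(b^{-0.65})$. For pairs that straddle it, the distance changes by $h_\infty$. Since $|Q_j-Q_{n+1}|\le1/\ell'$, their phase changes by at most $|h_\infty|/\ell'$ modulo $2\pi$, and the relative change of their envelope is of the same order. Their total contribution is $O(|h_\infty|/\ell')$, which is negligible.

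By Eq.~(\ref{length}), the deformation cannot lower $\av H-gL$ by more than $\ell^{-1/2}+o(1)$. Hence
\begin{equation}\label{B}
\frac1{\ell'}\int_{x_1-\Lambda}^{x_1+\Lambda}D\lesssim b^{-0.35}.
\end{equation}

\medskip
\noindent{\bf The amplitude.} Let $P$ be one of the probability densities $G_{n+1}$ and $2G_{n+1}1_{\pm x>0}$. By Eq.~(\ref{ode}), the corresponding mean field, $\av{A_{n+1}(0)}$ or $2\av{A^\pm_{n+1}(0)}$, equals $\int P|a|e^{i\Theta}+O(b^{-3/4})$. The region $|x|>\Lambda$ is negligible. Since $P(x)P(y)\le2G_{n+1}(x-y)/\ell'$, Eq.~(\ref{B}) gives
\[
0\le\Big(\int P|a|\Big)^2-\Big|\int P|a|e^{i\Theta}\Big|^2\lesssim b^{-0.35}.
\]
The density $P$ is a mixture of uniform densities on intervals $B$, for which the mean of $1/|B|$ is at most $1/\ell'$. So Eq.~(\ref{amp}) with $t=b^{-1/2}$ gives
\[
\int P\,(|a|^2+\ell^2|a'|^2)=Z_n+O(b^{-1/2}).
\]
Here $\ell^2|a'|^2\lesssim b^{-0.6}+\ell^2\kappa^2$, and $\int P\ell^2\kappa^2\lesssim b^{-1}$ by Eq.~(\ref{A}). The variance of $|a|$ is $O(b^{-2/3})$ by (a). All three moduli are therefore equal to $\sqrt{Z_n}+O(b^{-0.35})$. Since $0.35>\frac13$, this proves (a) at level $n+1$ with $m_{n+1}=\sqrt{Z_n}$. It also shows that $|m_{n+1}-m_n|\le3b^{-1/3}$.

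\medskip
\noindent{\bf The stress at the next scale.} Let $B_x$ be the interval of length $r_{n+1}$ centered at $x$, and let $z(x)$ be the increment of $\bar\Theta$ across it. Since $|J_n|\le C$, we have $\M_{n+1}J_n=\M_{n+1}\M J_n+O(r/r_{n+1})$. Eq.~(\ref{smooth}) then gives
\begin{equation}\label{Jnext}
\M_{n+1}J_n-m^2\ell q=O\big(b^{-0.7}|z|+b^{-1/3}\ell\,\M_{n+1}|\kappa|+b^{-0.9}\big).
\end{equation}
The function $D$ controls the phase only modulo $2\pi$, so we must also bound the windings. Put
\[
\alpha(x)=\frac1{\ell'}\int_{B_x}(D+b^{-1.2}),\qquad \xi(x)=\ell'\int_{B_x}(\kappa-q)^2 .
\]
By the definition of $D$, there is a point $y$ within $\ell'$ of $x$ such that $f=|\sin\frac12(\bar\Theta-\Theta(y))|$ obeys $\int_{B_x}f^2\lesssim\ell'\alpha$. The integral of $|\sin(t/2)|$ over any interval of length $|z|$ is at least $c\min(z^2,|z|)$. Thus
\[
\min(z^2,|z|)\lesssim\int_{B_x}f|\bar\Theta'|\lesssim\sqrt{\alpha\xi},\qquad\mbox{and so}\qquad z^2\lesssim\sqrt{\alpha\xi}+\alpha\xi .
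\]
Now average over $0\le x\le\ell_{n+2}$. By Eqs.~(\ref{A}) and (\ref{q}), the mean of $\alpha$ is $O(b^{-1})$ and that of $\xi$ is $O(1)$. By Eq.~(\ref{B}), $\alpha\lesssim b^{-0.35}$ everywhere. So the mean of $z^2$ is $O(b^{-0.35})$, and the mean square of Eq.~(\ref{Jnext}) is
\[
O\big(b^{-1.4-0.35}+b^{-2/3-1.7}+b^{-1.8}\big)=O(b^{-1.75}).
\]
Since $1.75>1.7$, this proves (b) at level $n+1$ and completes the induction step.

\section{The first scale}

We now prove $({\rm P}_1)$. The idea is that a long stretch of a low lying state can be removed at a very small cost, so it cannot contain much energy. In this section, $o(1)$ denotes a quantity that can be made arbitrarily small at fixed $\ell_1$, by taking $n_*$ large, then $\hbar$ small, and then $L$ large.

Consider the non-negative local energy
\[
V(B)=w\int_B(\nu-1)^2+\sum_{1\le j\le n_*}\epsilon_j\iint_{x\in B}G_j(x-y)[1-\cos2\pi(x-y)]\rho(dx)\rho(dy),
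\]
and let $R_*=(\ell_{n_*}\ell_{n_*+1})^{1/2}$. Both $\epsilon_{n_*+1}R_*$ and $\ell_{n_*}/R_*$ are $o(1)$. By Eqs.~(\ref{upper}) and (\ref{ff}), a low lying state has $\av{V(B)}\le C$ whenever $|B|\le R_*$. By averaging, we find $p\in[-2R_*,-R_*]$ such that
\begin{align*}
Y_p&=(\nu(p)-1)^2+\sum_{j\le n_*}\epsilon_j\ell_j\,\big(G_j*(\nu-1)^2\big)(p),\\
\tilde Y_p&=\sum_{j\le n_*}\epsilon_j\ell_j\iint\chi(x-p)G_j(x-y)[1-\cos2\pi(x-y)]\rho(dx)\rho(dy)
\end{align*}
have expectation $o(1)$. We choose $p'\in[R_*,2R_*]$ in the same way.

Measure $\int\chi(x-p)e^{-2\pi ix}\rho(dx)$ with $\varsigma=\hbar^{1/2}$, and let $z_p$ be the outcome divided by its modulus. Do the same at $p'$. By Eq.~(\ref{ims}), this costs at most $C\hbar$. If $|\nu(p)-1|\le\frac12$, the Cauchy--Schwarz inequality gives
\[
|e^{-2\pi iy}-z_p|^2\le C\int\chi(x-p)[1-\cos2\pi(x-y)]\rho(dx)+C|\mbox{measurement error}|^2 .
\]
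The opposite event has probability $o(1)$. Hence the quantities $d_j(p)=\int G_j(y-p)|e^{-2\pi iy}-z_p|^2\rho(dy)$ satisfy $\sum_{j\le n_*}\epsilon_j\ell_j\av{d_j(p)}=o(1)$, on average over the outcomes.

For each outcome, empty $[p,p']$ by localization. Then close the gap by moving the right part to the left through the distance $t\in(p'-p-1,p'-p]$ for which $e^{2\pi it}z_{p'}=z_p$. The kinetic energy, $v_0$ and $\mu$ contribute at most $Cw$ at the junction. The terms $j>n_*$ contribute $o(1)$. The factorization of $G_j$ bounds the remaining terms by
\[
C\sum_{j\le n_*}\epsilon_j\ell_j\big[d_j(p)\,G_j*\rho(p')+d_j(p')\,G_j*\rho(p)\big].
\]
This has expectation $o(1)$, because $d_j\le4G_j*\rho$ and $G_j*\rho\le C+C(G_j*(\nu-1)^2)^{1/2}$.

By Eq.~(\ref{squares}), the operation lowers $\av H+wL$ by at least $\av{V([-R_*/2,R_*/2])}-Cw-o(1)$. Since $(g+w)t=o(1)$, Eq.~(\ref{length}) implies
\begin{equation}
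\av{V([-R_*/2,R_*/2])}\le Cw .
\end{equation}
For $P=G_1$ or $2G_11_{\pm x>0}$, it follows that
\[
\Big\langle\Big(\int P\rho-1\Big)^2\Big\rangle\le\frac C{\ell_1},\qquad
\Big\langle\Big(\int P\rho\Big)^2-\Big|\int P\,S_1\Big|^2\Big\rangle\le\frac{Cw}{\epsilon_1\ell_1}=C\ell_1^{\gamma-1/2}.
\]
Both bounds are much smaller than $1/b_1$. Markov's inequality gives $({\rm P}_1)$ with $m_1=1$.

\section{Discussion}

We can now read off the Theorem. For large $\ell_1$, all $m_n$ are as close to $1$, and $Q_\infty$ as close to $2\pi$, as we wish. The statement on the density follows from Eq.~(\ref{squares}), because $g+w\le C\epsilon_{n_*+1}$.

Let $F_R(x)=R^{-1}\int_x^{x+R}e^{-iQ_\infty y}\rho(dy)$. Since $|Q_n-Q_\infty|\le1/\ell_n$, Eq.~(\ref{tame}) gives
\begin{equation}\label{last}
A_n(0)=\int G_n(x)e^{-i(Q_n-Q_\infty)x}F_R(x)\,dx+O(R/\ell_n)
\end{equation}
in mean square. In a translation invariant ground state, the triangle inequality and $({\rm P}_n)$ then give, for large $L$,
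\[
\av{|F_R(0)|^2}^{1/2}\ge(1-b_n^{-1/4})^{1/2}(m_n-b_n^{-1/3})-CR/\ell_n .
\]
Letting $L\to\infty$ and then $n\to\infty$ proves Eq.~(\ref{main}).

The sharp states of Section~\ref{MF} have excess at most $\ell_n^{-1/2}$ and satisfy $|\av{A_n(0)}|\ge m_n-2b_n^{-1/3}$. By Eq.~(\ref{last}), for large $n$ a translate of such a state obeys Eq.~(\ref{wave}). This completes the proof.

The sharp states play the role of the crystalline superpositions of low lying levels in Ref.~\cite{Prodan}. They are obtained from the exact ground state by multiplication with a function of the positions, and their total excess energy tends to zero. The amplitude of their density wave is close to that of the Slater determinant used in Eq.~(\ref{ff}). The connection between the mean field crystal and the exact low lying states therefore survives with a quadratic dispersion and a decaying interaction.

The proof also shows where zero temperature enters. Aligning one block at level $n$ gains an energy of order $\ell_n^{-\gamma}$, which tends to zero. At positive temperature, selecting the phase of the block would cost a free energy that does not tend to zero. In the ground state the cost is given by Eq.~(\ref{ims}), and it is far smaller than the gain.

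\section{Conclusions}

A 1D Fermi gas with ordinary kinetic energy and a fixed, bounded, repulsive pair potential can crystallize in its exact ground state, even when the potential decays faster than $|x|^{-2}$. Its density correlations do not decay, so this phase is a charge-density wave and not a Luttinger liquid. For the interactions constructed here, this answers the question raised at the end of Ref.~\cite{Prodan}.

The result has clear limits. The model is strongly coupled and is not exactly solvable, and we have not studied its melting transition. The numbers $Q_n$ and $\lambda_n$ are defined by minimization rather than in closed form. We prove the existence of a Bragg peak, but do not exclude additional weak modulations of the density. Finally, the exponent $\gamma$ is very small. The lattice predictions \cite{LTG,MGG} suggest that every $\gamma<1$ should be possible. The main obstacle in the present approach is the constant price of a cut in Eq.~(\ref{lower}), which limits the precision of the stress bound (\ref{stress}).

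\end{document}
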